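\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\bP}{\mathbb P}
\newcommand{\bH}{\mathbb H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fP}{\mathfrak P}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\begin{document}
\title{On the Jacobians of isospectral Riemann surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
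\maketitle

\section{Introduction}

G.~Prasad and Rapinchuk \cite{PR1}, \cite{PR2} extract arithmetic information from the lengths of closed geodesics by producing elements of the fundamental group with prescribed behavior at finitely many places and with independent splitting fields. We use such elements in part of our study of an invariant that they do not consider, and that varies within a commensurability class: the Jacobian.

By a \emph{surface} we mean a connected compact Riemann surface $X$ of genus at least $2$, with its hyperbolic metric. Let $J(X)$ be its Jacobian, and let $m_X(\ell)$ be the number of its oriented primitive closed geodesics of length $\ell$. By Huber's theorem (cf.\ \cite{Bu}), two surfaces $X_1$ and $X_2$ have the same Laplace spectrum if and only if $m_{X_1}=m_{X_2}$. We will answer two questions about such an \emph{isospectral} pair:

\vskip2mm
\noindent (1) \emph{Are $J(X_1)$ and $J(X_2)$ isogenous, at least after a Galois conjugation?}

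\vskip1mm
\noindent (2) \emph{If $X_1$ is uniformized by a congruence group, is the same true of $X_2$?}
\vskip2mm

The first question is the subject of a conjecture of D.~Prasad and Rajan \cite{PRa} (see also \cite{Ra}). Regarding the Laplacian as an archimedean counterpart of the Frobenius, they proposed, as an analog of Tate's isogeny theorem, that every isospectral pair satisfies the condition

\vskip2mm
\noindent $(J)$ \ $J(X_1)$ is isogenous to $\sigma J(X_2)$ for some automorphism $\sigma$ of the field $\C$.
\vskip2mm

\noindent (They also ask that $\sigma$ preserve the spectrum of $X_2$; this will make no difference below.) Some conjugation has to be allowed, since a surface is isometric to its mirror image. They verified the conjecture for the examples of Vign\'eras \cite{Vi}, and for those obtained by Sunada's method \cite{Su} from a group of holomorphic automorphisms; on the latter see also \cite{GMW}. As far as we know, no other cases have been settled. We show that the conjecture is false in general, even for arithmetic surfaces, and that it is true whenever one of the two surfaces is a congruence surface. (The definitions of arithmetic and congruence surfaces are recalled in \S\ref{S:dens}.)

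\vskip2mm
\noindent{\bf Theorem 1.} \emph{There exist isospectral surfaces $X_1$ and $X_2$ such that
$$\dim_\Q \End J(X_1)\otimes\Q\ >\ \dim_\Q\End J(X_2)\otimes\Q .$$
In particular, $(J)$ fails for them. One can take $X_1$ and $X_2$ to be}

\vskip1mm
\noindent \ (i) \emph{of genus $13$ and defined over $\Q(i)$, or}

\noindent (ii) \emph{arithmetic and of genus $201$.}
\vskip2mm

(Equations for the first pair are given in Example \ref{E:13}.)

For congruence surfaces, much less than isospectrality is needed. Set
$$\Delta(X_1,X_2)=\{\ell>0 \mid m_{X_1}(\ell)\neq m_{X_2}(\ell)\}.$$

\noindent{\bf Theorem 2.} \emph{Let $X_1$ and $X_2$ be congruence surfaces. Then one of the following holds:}

\vskip1mm
\noindent (a) \emph{$\Delta(X_1,X_2)$ spans an infinite-dimensional vector space over $\Q$;}

\noindent (b) \emph{$\Delta(X_1,X_2)$ lies in finitely many lines $\Q\ell$, and $X_1$, $X_2$ have models over a number field over which their Jacobians are isogenous.}
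\vskip2mm

The next result answers question (2).

\vskip2mm
\noindent{\bf Theorem 3.} \emph{A surface isospectral to a congruence surface is itself a congruence surface.}

\vskip2mm
\noindent{\bf Corollary 1.} \emph{If $X_1$ is a congruence surface and $X_2$ is isospectral to it, then $(J)$ holds with $\sigma=\mathrm{id}$. Moreover, $X_1$ and $X_2$ have models with the same Hasse--Weil zeta function over some number field.}
\vskip2mm

Reid \cite{Re} proved that a surface isospectral to an arithmetic one is arithmetic and commensurable with it. Katz and McReynolds \cite{KM} recently showed that certain principal congruence surfaces are determined by their spectrum. By Vign\'eras's examples, this stronger conclusion cannot hold for all congruence surfaces. One weakened form of the conjecture remains open: we do not know whether the spectrum of an arbitrary surface determines the isogeny class of $J(X)\times\overline{J(X)}$. The pairs in Theorem 1 are not counterexamples to that.

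The proof of Theorem 2 adapts the construction of independent elements in prescribed local conjugacy classes (\cite{PR2}, Theorem 3.4 and Lemma 2.1). There one asks only whether such elements exist in a given group, whereas here we count them. Independence makes the count proportional to a local density (\S\ref{S:dens}), so the multiplicities of lengths determine these densities (\S\ref{S:ind}). The same densities control the traces of Hecke operators, hence the Jacobian (\S\ref{S:Hecke}). The counting is classical, and the cancellation behind it is a simple case of the one studied by Labesse and Langlands \cite{LL}.

The proof of Theorem 4.2 in \cite{PR2} rules out an isogeny by comparing the split ranks of a torus at two conjugate places. In \S\ref{S:red} we use toric ranks of reductions in a similar way, to show that a certain abelian variety is not isogenous to its complex conjugate. This variety enters a Sunada-type construction with an antiholomorphic symmetry; orientation-reversing symmetries were used for a different purpose in \cite{BW}. Theorems 1--3 are derived in \S\ref{S:Jac}. No conjecture from transcendental number theory is needed.

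\vskip2mm
\noindent{\bf Notations.} For a number field $k$, we write $\A$ and $\A_f$ for its rings of adeles and finite adeles. For a finite set $S$ of finite places, a subscript $S$ indicates the product of the completions at $v\in S$. The upper half-plane is denoted by $\bH$, and isogeny by $\sim$.

\section{Local densities}\label{S:dens}

Let $k$ be a totally real number field, and let $D$ be a quaternion division algebra over $k$ that splits at exactly one archimedean place $v_0$. Fix a maximal order $\cO$ of $D$. A superscript $1$ refers to elements of reduced norm $1$, and $\cO^1(N)$ is the group of $x\in\cO^1$ with $x\equiv1 \bmod N$. An element $x\in D$ of totally positive norm defines, through $v_0$, an element $[x]\in\mathrm{PSL}_2(\R)$.

A surface is \emph{arithmetic} if, for some such data, it has the form $\Gamma\backslash\bH$ with $\Gamma$ torsion-free and commensurable with $[\cO^1]$. Every element of $\Gamma$ is then of the form $[x]$ (cf.\ \cite{MR}, Ch.~8). It is a \emph{congruence surface} if $\Gamma$ contains some $[\cO^1(N)]$. Two arithmetic surfaces that are commensurable as Riemannian manifolds can be described with the same $k$, $D$ and $\cO$. Orientations cause no difficulty here, because $D$ has elements whose norm is negative at $v_0$.

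In \S\S\ref{S:dens}--\ref{S:Hecke} we fix two such commensurable surfaces $X_i=\Gamma_i\backslash\bH$, and $X=\Gamma\backslash\bH$ stands for either of them. The reduced norm gives a homomorphism $\Gamma\to k^\times/k^{\times2}$ with finite image, of order $d(\Gamma)$. Let $\cN\ni1$ be a set of representatives for the union of the two images. For $n\in\cN$ set
$$\Gamma[n]=\{x\in D\mid \Nrd x=n,\ [x]\in\Gamma\}.$$
Then $\Gamma[1]$ is a group containing $-1$ whose image has index $d(\Gamma)$ in $\Gamma$. Each $\Gamma[n]$ is either empty or a two-sided coset of $\Gamma[1]$.

By strong approximation, the closure $\cK$ of $\Gamma[1]$ in $D^1(\A_f)$ is a compact open subgroup, and $D^1(\A_f)=\cK D^1$. The surface $X$ is a congruence surface precisely when $\Gamma[1]=D^1\cap\cK$.

Choose an even integer $N_0$, and let $S$ be the set of places of $k$ dividing it. If $N_0$ is sufficiently divisible, then $D$ splits at all finite $v\notin S$, the elements of $\cN$ are units outside $S$, and for both groups the closure of $\Gamma[n]$ has the form
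\begin{equation}\label{E:closure}
\cK_S[n]\times\prod_{v\notin S}\cO_v[n],\qquad\text{where }\ \cO_v[n]=\{x\in\cO_v\mid\Nrd x=n\}.
\end{equation}
We may also assume that $\cK_S:=\cK_S[1]$ contains every element of $\cO^1_S$ that is congruent to $1$ modulo $N_0$.

Fix a Haar measure on $D^1_S$, and transport it by translation to the set of elements of $D_S$ of norm $n$. Call $t\in k_S$ \emph{regular} if $t_v^2\ne4n$ for all $v\in S$. Let $Y_{t,n}$ be the variety of elements of $D$ with trace $t$ and norm $n$. The trace map is a submersion over the regular set, so each regular fiber $Y_{t,n}(k_S)$ carries a fiber measure $\mu_t$. This measure is invariant under conjugation by $D_S^\times$.

\vskip2mm
\noindent{\bf Definition 1.} The \emph{local densities} of $\Gamma$ are the functions
$$\varphi_{\Gamma,n}(t)=\frac{\mu_t\bigl(Y_{t,n}(k_S)\cap\cK_S[n]\bigr)}{d(\Gamma)\vol(\cK_S)}\qquad(n\in\cN,\ t\ \text{regular}).$$

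\noindent They are even and locally constant, and $\varphi_{\Gamma,n}(t)>0$ if and only if $t$ is the trace of an element of $\cK_S[n]$.
\vskip2mm

Let $t,s\in k$ be integral outside $S$, with $s$ totally positive. Suppose that $L=k[z]/(z^2-tz+s)$ is a field that embeds in $D$. Write $Y=Y_{t,s}$, and let $T$ be the norm-one torus of $L/k$. The centralizer $T_x$ of $x\in Y$ in $D^1$ is identified with $T$ by $z\mapsto x$. Fix Haar measures on $T(k\otimes\R)$ and $T(\A_f)$, and a nonzero $D_S^\times$-invariant measure $\mu$ on $Y(k_S)$. Given a compact open set $\Omega_S\subset Y(k_S)$ stable under conjugation by $\cK_S$, put
$$\Omega=\Omega_S\times\prod_{v\notin S}\bigl(Y(k_v)\cap\cO_v\bigr),\qquad
M=\sum_x\vol\bigl(T_x(k\otimes\R)/(T_x(k)\cap\Gamma[1])\bigr),$$
where $x$ runs over the $\Gamma[1]$-conjugacy classes in $Y(k)\cap\Omega$.

\begin{lemma}\label{L:mass}
Let $X$ be a congruence surface. Assume that $L$ is complex at $v_0$, or that $L/k$ is ramified at a finite place outside $S$. Then
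$$M=c\,\mu(\Omega_S)/\vol(\cK_S),$$
where $c>0$ is independent of $\Gamma$ and $\Omega_S$.
\end{lemma}

\begin{proof}
Fix $x\in Y(k)$. By the Skolem--Noether theorem, $Y(k)=D^\times/L^\times$, and similarly over $\A_f$. The orbits of $D^1(\A_f)$ in $Y(\A_f)$ are open, and each carries the quotient measure of $D^1(\A_f)/T(\A_f)$. Conjugation by $D^\times(\A_f)$ preserves the Haar measure of $D^1(\A_f)$ and the identifications of centralizers. So these measures fit together to a $D^\times(\A_f)$-invariant measure $\nu$ on $Y(\A_f)$. The sets $Y(k_v)\cap\cO_v$, $v\notin S$, are nonempty, hence $\nu(\Omega)=c'\mu(\Omega_S)$ with $c'>0$.

We first compute the contribution to $M$ of the $D^1$-orbit of $x$. Since $D^1(\A_f)=\cK D^1$ and $\Gamma[1]=D^1\cap\cK$, the classes in this orbit correspond to
$$\cK\backslash\{g\in D^1(\A_f)\mid gxg^{-1}\in\Omega\}/T_x(k).$$
Put $U_g=g^{-1}\cK g\cap T_x(\A_f)$. The classes inside one double coset $\cK gT_x(\A_f)$ contribute $\vol(T(\A)/T(k))/\vol(U_g)$ in total. The image of this double coset in $Y(\A_f)$ has measure $\vol(\cK)/\vol(U_g)$. Thus the orbit of $x$ contributes
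\begin{equation}\label{E:orbit}
\vol(T(\A)/T(k))\cdot\nu\bigl(\Omega\cap D^1(\A_f)\cdot x\bigr)/\vol(\cK).
\end{equation}

The reduced norm identifies the set of rational orbits with $\Nrd(D^\times)/N(L^\times)$, and the set of adelic orbits with $\A_f^\times/N(\A_{L,f}^\times)$. Here $\Nrd(D^\times)$ consists of the elements positive at all real places $v\neq v_0$, and $L$ is complex at these places. By class field theory and the Hasse norm theorem, the first set injects into the second.

If $L$ is complex at $v_0$, the sign at $v_0$ is unrestricted and the map is bijective. Summing (\ref{E:orbit}) then gives the lemma. Otherwise, the image is the kernel of the quadratic character $\omega$ of $L/k$ on $\A_f^\times$. Let $v\notin S$ be ramified in $L$, and pick $b\in\cO_v^\times$ with $\omega_v(\Nrd b)=-1$. Conjugation by $b$ preserves $\Omega$ and $\nu$, and it interchanges the adelic orbits that contain a rational point with those that do not. So the former account for exactly half of $\nu(\Omega)$, and the lemma follows again.
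\end{proof}

Set $w_X(\ell)=\sum_{j\geqslant1}(\ell/j)\,m_X(\ell/j)$. This is the sum of the primitive lengths over the conjugacy classes of $\Gamma$ of translation length $\ell$. By considering the shortest discrepancy on a line, one sees that
\begin{equation}\label{E:line}
\Q\ell\ \text{ meets }\ \Delta(X_1,X_2)\iff w_{X_1}\neq w_{X_2}\ \text{ somewhere on }\ \Q\ell .
\end{equation}

\begin{cor}\label{C:length}
Let $X_1$, $X_2$ be congruence surfaces. Let $x\in\Gamma_1[n]\cup\Gamma_2[n]$ be noncentral, with trace $t$ and translation length $\ell$. If $k[x]/k$ is ramified at a finite place outside $S$, then there is $c>0$ such that $w_{X_i}(\ell)=c\,\varphi_{\Gamma_i,n}(t)$ for $i=1,2$.
\end{cor}

\begin{proof}
We have $4\cosh^2(\ell/2)=t^2/n$ at $v_0$, so $\ell$ determines $n\in\cN$ and $\pm t$. Hence the elements of $\Gamma$ of translation length $\ell$ correspond bijectively to those of $Y_{t,n}(k)\cap\Gamma[n]$. This set is $Y(k)\cap\Omega$ for $\Omega_S=Y_{t,n}(k_S)\cap\cK_S[n]$.

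Up to a constant factor, $M$ is the sum of the primitive lengths for the normal subgroup $[\Gamma[1]]$ of $\Gamma$. Suppose that passing to this subgroup multiplies the primitive length of a class by $e$. Then the class splits into $d(\Gamma)/e$ classes. So $M$ is a constant multiple of $d(\Gamma)w_X(\ell)$, and Lemma \ref{L:mass} applies.
\end{proof}

\section{Existence of independent elements}\label{S:ind}

The following is a version of Theorem 3.4 and Lemma 2.1 of \cite{PR2} for our groups. It also arranges the ramification required in Corollary \ref{C:length}.

\begin{prop}\label{P:ind}
Let $U\subset\cK_S[n]$ be open and nonempty. There is an infinite sequence $x_1,x_2,\ldots$ in $\Gamma[n]\cap U$ such that

\vskip1mm
\noindent \ {\rm(i)} each $L_j=k[x_j]$ is a quadratic field extension of $k$, ramified at a place $v_j\notin S$ that is unramified in $L_1,\ldots,L_{j-1}$;

\noindent {\rm(ii)} the translation lengths $\ell_j$ of the $[x_j]$ are linearly independent over $\Q$.
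\end{prop}

\begin{proof}
Suppose that $x_1,\ldots,x_{j-1}$ have been found. Pick a finite place $v=v_j\notin S$ that is unramified in the preceding fields and at which $n$ is a square. The elements $x\in\cO_v[n]$ for which $(\Trd x)^2-4n$ has valuation $1$ form an open set. It is nonempty, since it contains a matrix whose trace is $2\sqrt n$ plus a uniformizer. By (\ref{E:closure}), this set contains some $x_j\in\Gamma[n]\cap U$, which proves (i).

As $\Gamma$ is cocompact and torsion-free, $[x_j]$ is hyperbolic. So $\varepsilon_j=e^{\ell_j}$ is the ratio of the two eigenvalues of $x_j$. Its conjugate over $k$ is $\varepsilon_j^{-1}$, hence every nontrivial power of $\varepsilon_j$ generates $L_j$. A nontrivial linear relation among the lengths would therefore put some $L_j$ inside $L_1\cdots L_{j-1}$, contrary to (i).
\end{proof}

\begin{thm}\label{T:dich}
Let $X_1$, $X_2$ be commensurable congruence surfaces.

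\vskip1mm
\noindent \ {\rm(i)} If $\varphi_{\Gamma_1,n}\neq\varphi_{\Gamma_2,n}$ for some $n\in\cN$, then $\Delta(X_1,X_2)$ spans an infinite-dimensional $\Q$-vector space.

\noindent {\rm(ii)} Otherwise, $\Delta(X_1,X_2)$ lies in finitely many lines.
\end{thm}

\begin{proof}
(i): We may assume that $\varphi_{\Gamma_1,n}>\varphi_{\Gamma_2,n}$ on a nonempty open set of regular traces. The preimage $U$ of this set in the closure of $\Gamma_1[n]$ in $D_S$ is open and nonempty. Let $\ell_j$ be the lengths provided by Proposition \ref{P:ind}. By Corollary \ref{C:length}, $w_{X_1}(\ell_j)>w_{X_2}(\ell_j)$. So by (\ref{E:line}), each of the independent lines $\Q\ell_j$ meets $\Delta(X_1,X_2)$.

(ii): By Corollary \ref{C:length}, the functions $w_{X_i}$ can differ only at the lengths of elements $x$ for which $k[x]/k$ is unramified at all finite places outside $S$. There are finitely many such quadratic extensions $L$. For each of them, the numbers $e^\ell$ are units of $L$ of relative norm $1$. These units form a group of rank one, because $v_0$ is the only archimedean place that splits in $L$. So each $L$ contributes a single line.
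\end{proof}

\section{Hecke operators}\label{S:Hecke}

\begin{thm}\label{T:isog}
Let $X_1$, $X_2$ be commensurable congruence surfaces with $\varphi_{\Gamma_1,n}=\varphi_{\Gamma_2,n}$ for all $n\in\cN$. Then they have models over a number field $k'$ whose Jacobians are $k'$-isogenous.
\end{thm}

\begin{proof}
Let $\Lambda_N$ be the group of $x\in\cO^\times$ that have totally positive norm and satisfy $x\equiv1\bmod N$. By Chevalley's theorem on units \cite{Ch}, there is a multiple $N$ of $N_0$ such that the norm of every $x\in\Lambda_N$ is the square of a unit congruent to $1$ modulo $N_0$. Then $[\Lambda_N]\subset\Gamma_1\cap\Gamma_2$, so the curve $Z=[\Lambda_N]\backslash\bH$ covers both $X_i$.

Let $\mathcal P$ be the set of primes $\fp=(\pi)$ of $k$, with $\pi$ totally positive and congruent to $1$ modulo a fixed high power of $N$. These are the primes that split completely in a certain ray class field. At every $v\mid N$, the element $\pi$ has a square root congruent to $1$ modulo $N$. We write $\varpi\in k_S$ for this root at the places of $S$.

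Let $q$ be the norm of $\fp$. By strong approximation, there are $\alpha_0,\ldots,\alpha_q\in\cO$ of norm $\pi$ and congruent to $1$ modulo $N$, such that $\cO_\fp[\pi]=\bigsqcup_j\cO^1_\fp\alpha_j$. The operator $T_\pi=\sum_j[\alpha_j]^*$ is the Hecke operator at $\fp$ on $H^*(Z)$.

We use the congruence relation of Shimura \cite{Sh} (see also \cite{Ca}, \S10). It states that $Z$ has a model over the ray class field modulo $N\infty$ such that, for almost all $\fp\in\mathcal P$,
\begin{equation}\label{E:ES}
T_\pi=\mathrm{Fr}+q\,\mathrm{Fr}^{-1}
\end{equation}
on the first \'etale cohomology of $Z$. Here $\mathrm{Fr}$ is the geometric Frobenius at any prime above $\fp$. (The diamond operator at $\fp$ is trivial because $\pi\equiv1\bmod N$.)

\vskip1mm
\emph{Step 1: $T_\pi$ preserves $H^*(X)$.} Let $\Sigma[n]$ be the set of $x\in D$ of norm $n\pi$ that lie in $\cO_v$ for all finite $v\notin S$ and satisfy $\varpi^{-1}x\in\cK_S[n]$. We have $\varpi^{-1}\alpha_j\in\cK_S$. For $x\in\Sigma[n]$ there is a unique $j$ with $x\alpha_j^{-1}\in\cO_\fp^\times$. For this $j$, the element $x\alpha_j^{-1}$ lies in the set (\ref{E:closure}), hence in $\Gamma[n]$ by the congruence property. Thus $\Sigma[n]=\bigsqcup_j\Gamma[n]\alpha_j$.

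It follows that the image $\Sigma$ of $\bigcup_n\Sigma[n]$ in $\mathrm{PSL}_2(\R)$ is $\bigsqcup_j\Gamma[\alpha_j]$. The same argument with the sides interchanged shows that $\Sigma\Gamma=\Sigma$. So $\Sigma$ defines a correspondence on $X$, which induces $T_\pi$ on $H^*(X)\subset H^*(Z)$.

\vskip1mm
\emph{Step 2: the trace of $T_\pi$.} The fixed points of this correspondence are in bijection with the $\Gamma$-conjugacy classes of elliptic elements of $\Sigma$. Let $f$ be their number. As $n\pi$ is not a square, $\Sigma$ does not contain the identity, so each fixed point has index $1$. The Lefschetz formula gives
$$\tr(T_\pi\mid H^1(X))=2(q+1)-f .$$

An element of $\Gamma$ commuting with an elliptic element fixes a point of $\bH$, and is therefore trivial. Hence the elliptic elements of $\bigcup_n\Sigma[n]$ form exactly $2d(\Gamma)f$ classes under $\Gamma[1]$, each with centralizer $\{\pm1\}$.

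We count these classes according to their norm $n\pi$ and trace $t$. The field $L$ is complex at $v_0$, so Lemma \ref{L:mass} applies with $\Omega_S=Y_{t,n\pi}(k_S)\cap\varpi\cK_S[n]$. Multiplication by $\varpi$ identifies $Y_{t/\varpi,n}(k_S)$ equivariantly with $Y_{t,n\pi}(k_S)$. We obtain
$$f=\sum_{n,t}c(t,n\pi)\,\varphi_{\Gamma,n}(t/\varpi).$$
The sum is over $n\in\cN$ and the $t\in k$, integral outside $S$, for which $t^2<4n\pi$ at $v_0$ and $Y_{t,n\pi}(k)\ne\varnothing$. Only finitely many terms are nonzero, and the constants $c(t,n\pi)$ do not depend on $\Gamma$. Thus $T_\pi$ has the same trace on $H^1(X_1)$ and on $H^1(X_2)$.

\vskip1mm
\emph{Step 3: the isogeny.} Choose a number field $k'$ that contains the ray class fields above, and over which the curves $X_i$ and the maps $Z\to X_i$ are defined. Then $H^1(X_i)$ is a Galois submodule of $H^1(Z)$. By Poincar\'e duality, $\mathrm{Fr}$ and $q\,\mathrm{Fr}^{-1}$ have the same trace on it.

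Almost every prime of $k'$ of degree one over $k$ lies above a prime in $\mathcal P$, and such primes have density one. By (\ref{E:ES}) and Step 2, their Frobenius elements have equal traces on $H^1(X_1)$ and $H^1(X_2)$. The Chebotarev density theorem and the semisimplicity and isogeny theorems of Faltings \cite{Fa} now give a $k'$-isogeny between the Jacobians.
\end{proof}

\section{Reduction at conjugate places}\label{S:red}

Let $\Xi\subset\bP^1(\overline\Q)\subset\bP^1(\C)$ be a finite set of even cardinality. The subsets of $\Xi$ of even cardinality form an $\mathbb F_2$-vector space under symmetric difference, which we write as $+$. For a nonempty even subset $\lambda$, let $J_\lambda$ be the Jacobian of the double cover of $\bP^1$ branched exactly over $\lambda$. A bar denotes complex conjugation, so that $J_{\bar\lambda}=\overline{J_\lambda}$.

Fix a place $\fP$ of $\overline\Q$ of odd residue characteristic. Reduction modulo $\fP$ partitions $\Xi$ into \emph{clusters}. We assume that

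\vskip1mm
\noindent (H1) every cluster has odd cardinality, and all $\fP$-adic distances between distinct points of a given cluster are equal.
\vskip1mm

For an abelian variety $P$ over $\overline\Q$, let $\tau(P)$ be the dimension of the toric part of its semistable reduction at $\fP$. This number is additive on products and invariant under isogeny. The next lemma is a special case of the standard description of the reduction of hyperelliptic curves (cf.\ \cite{DDMM}).

\begin{lemma}\label{L:toric}
Suppose that some cluster meets $\lambda$ in an odd number of points. Then $\tau(J_\lambda)$ is the number of clusters that meet $\lambda$ in a positive even number of points.
\end{lemma}

\begin{proof}
By (H1), over a finite extension there is a model of $\bP^1$ in which the points of $\lambda$ specialize to distinct smooth points, and whose special fiber is a star. The star has a central line, and one further line for each cluster containing at least two points of $\lambda$.

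After a further extension, the normalization of this model in the double cover is semistable. Its special fiber is branched over the marked points and over the nodes belonging to clusters that meet $\lambda$ in an odd number of points. It is \'etale over the other nodes. Each line carries a branch point, so its preimage is irreducible. The dual graph is therefore the star with the edges of the even clusters doubled, and its first Betti number is $\tau(J_\lambda)$.
\end{proof}

Let $V=\{g_1=1,g_2,g_3,g_4\}$ be a Klein four-group of M\"obius transformations commuting with complex conjugation. Suppose that $\Xi$ is stable under $V$ and under conjugation. Let $a\in\Xi$, put $a_j=g_ja$ and $A=\{a_1,\ldots,a_4\}$, and assume that

\vskip1mm
\noindent (H2) $A$ consists of four points, lying two each in two clusters, and the points of $\bar A$ lie in four other clusters, all of the same cardinality.
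\vskip1mm

\noindent By (H1), $\Xi$ is then strictly larger than $A\cup\bar A$. Define
$$\lambda_j=\{a_j\}\cup\bigl(\bar A\setminus\{\bar a_j\}\bigr)=g_j\lambda_1,\qquad P=J_{\lambda_1}\times J_{\Xi+\lambda_1}.$$

\begin{prop}\label{P:chiral}
Under {\rm(H1)} and {\rm(H2)}, $P$ is not isogenous to $\overline P$.
\end{prop}

\begin{proof}
Let $Z\ni a$ and $Z'$ be the two clusters meeting $A$. Each has at least three points. Put $\epsilon=0$ if the clusters meeting $\bar A$ are single points, and $\epsilon=1$ otherwise.

The set $\lambda_1$ has one point in $Z$ and one in each of three clusters meeting $\bar A$. By Lemma \ref{L:toric}, $\tau(J_{\lambda_1})=0$ and $\tau(J_{\Xi+\lambda_1})=1+3\epsilon$.

The set $\bar\lambda_1$ has one point in $Z$, two in $Z'$, and one in the cluster of $\bar a$. So $\tau(J_{\bar\lambda_1})=1$ and $\tau(J_{\Xi+\bar\lambda_1})=1+\epsilon$. (For both complementary sets, $Z'$ is a cluster with odd intersection, as the lemma requires.)

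Thus $\tau(P)=1+3\epsilon$ and $\tau(\overline P)=2+\epsilon$, and these differ for both values of $\epsilon$.
\end{proof}

\begin{example}\label{E:13}
Let $V$ consist of the maps $z\mapsto\pm z^{\pm1}$, with $g_2z=-z$ and $g_3z=1/z$. Take $a=3+2i$ and $\Xi=A\cup\bar A\cup\{0,\infty\}$, and let $\fP$ lie above the prime $(a)$ of $\Z[i]$, of norm $13$. Then $\bar a\equiv6$ and $1/\bar a\equiv-2$ modulo $\fP$. The clusters are $\{0,\pm a\}$, $\{\infty,\pm1/a\}$, and the four single points of $\bar A$. So (H1) and (H2) hold.

The surfaces $X_1$ and $X_2$ that \S\ref{S:Jac} attaches to these data are the smooth projective curves given by
$$y_0^2=z(z^2-a^2)(z^2-a^{-2})(z^2-\bar a^2)(z^2-\bar a^{-2}),\qquad y_1^2=(z^2-a^2)(z^2-\bar a^2),$$
together with, respectively,
$$y_2^2=(z-a)(z+\bar a)(z^2-\bar a^{-2})\qquad\text{and}\qquad y_2^2=(z-a^{-1})(z+\bar a^{-1})(z^2-\bar a^2).$$
\end{example}

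\begin{example}\label{E:201}
Identify $E=\C/\Z[i]$ with the curve $y^2=4x^3-4x$, compatibly with complex conjugation, and let $x\colon E\to\bP^1$ be the coordinate function. The translations by $E[2]$ descend to a Klein four-group $V$ that commutes with conjugation. Set
$$\Xi=x(E[2])\ \cup\ x\bigl(\{u\in E\mid 10u\in\{1/2,\,i/2\}\}\bigr).$$
This set has $4+100$ points, and it is stable under $V$ and under conjugation.

The curve $E$ has good ordinary reduction at $5$. Choose $\fP$ above $5$ so that the kernel of reduction on $E[20]$ is $E[2+i]$. The points of $x(E[2])$ are then clusters by themselves. Every other cluster has the form $x(u+E[2+i])$, where the $2$-primary part of $u$ has order $4$, so it consists of five points. The map $x$ is \'etale at the reduction of $u$, and the nonzero points of $E[2+i]$ are all at the same distance from $0$. This gives (H1).

Let $u_0=1/4+1/(2+i)$ and $a=x(u_0)$. Since $2u_0\notin E[2]$, the orbit $A$ has four points. Modulo $E[2+i]$ we have $-u_0\equiv u_0+1/2$, so $A$ lies in two clusters, with two points in each. The $5$-primary part of $\bar u_0$ has nonzero reduction, so the points of $\bar A$ lie in four other clusters. This gives (H2).

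Finally, the sphere with cone points of order $2$ along $\Xi$ is an arithmetic orbifold. Indeed, give order $4$ to each of the three branch points of $E\to E/\langle i\rangle$, and consider the map $E/\{\pm1\}\to E/\langle i\rangle$ induced by $u\mapsto10u$. Over these three points its local degree is $2$ on $\Xi$ and $4$ off $\Xi$, and it is unramified elsewhere. So our orbifold covers the triangle orbifold of signature $(4,4,4)$, which is arithmetic \cite{Ta}.
\end{example}

\section{Jacobians of isospectral surfaces}\label{S:Jac}

\noindent\emph{Proof of Theorem 1.} Keep the notations and hypotheses of Proposition \ref{P:chiral}. Let $\Pi\backslash\bH$ be the hyperbolic orbifold given by $\bP^1(\C)$ with cone points of order $2$ along $\Xi$. The characters $\Pi\to\{\pm1\}$ correspond to the even subsets of $\Xi$.

For a subspace $W$ of characters, let $X_W$ be the cover defined by the intersection of their kernels. If $\Xi\in W$, this intersection is torsion-free, so $X_W$ is a surface and its hyperbolic metric is pulled back from the orbifold. Decomposing under the covering group, we get
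\begin{equation}\label{E:decomp}
L^2(X_W)=\bigoplus_{\lambda\in W}L^2(\Pi\backslash\bH,\lambda),\qquad J(X_W)\sim\prod_{0\neq\lambda\in W}J_\lambda .
\end{equation}
The elements of $V$ and complex conjugation are isometries of the orbifold. So the Laplace spectrum of $L^2(\Pi\backslash\bH,\lambda)$ does not change when $\lambda$ is replaced by $g_j\lambda$ or by $\bar\lambda$.

We have $\lambda_j=\bar A+\{a_j,\bar a_j\}$ and $\bar\lambda_j=A+\{a_j,\bar a_j\}$. Hence
$$\lambda_1+\lambda_2=\lambda_3+\bar\lambda_4=\{a_1,a_2,\bar a_1,\bar a_2\}=:\kappa .$$
Let $W_0=\{0,\kappa,\Xi,\Xi+\kappa\}$. The sets
\begin{align*}
W_1&=W_0\cup\{\lambda_1,\ \lambda_2,\ \Xi+\lambda_1,\ \Xi+\lambda_2\},\\
W_2&=W_0\cup\{\lambda_3,\ \bar\lambda_4,\ \Xi+\lambda_3,\ \Xi+\bar\lambda_4\}
\end{align*}
are therefore three-dimensional subspaces containing $\Xi$. Put $X_i=X_{W_i}$. By (\ref{E:decomp}), these surfaces are isospectral, and
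$$J(X_1)\sim R\times P\times P,\qquad J(X_2)\sim R\times P\times\overline P,$$
where $R=J_\kappa\times J_\Xi\times J_{\Xi+\kappa}$. Note that $\overline R\simeq R$.

Consider the free abelian group on the isogeny classes of simple complex abelian varieties. The pairing $\langle Q,Q'\rangle=\dim_\Q\Hom(Q,Q')\otimes\Q$ extends to a positive definite symmetric bilinear form on this group, invariant under all automorphisms of $\C$. In particular, $\langle R,P\rangle=\langle R,\overline P\rangle$ and $\langle P,P\rangle=\langle\overline P,\overline P\rangle$. Consequently,
$$\langle J(X_1),J(X_1)\rangle-\langle J(X_2),J(X_2)\rangle=\langle P-\overline P,\,P-\overline P\rangle,$$
which is positive by Proposition \ref{P:chiral}. This is the asserted inequality. It excludes $(J)$, because the dimension of the endomorphism algebra is unchanged by isogenies and by automorphisms of $\C$.

By the Riemann--Hurwitz formula, $X_1$ and $X_2$ have genus $2|\Xi|-7$. So Example \ref{E:13} gives (i), and Example \ref{E:201} gives (ii). \hfill$\Box$

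\vskip3mm
\noindent\emph{Proof of Theorem 2.} If $X_1$ and $X_2$ are commensurable, the result follows from Theorems \ref{T:dich} and \ref{T:isog}.

If they are not, we apply Theorem 5.3 of \cite{PR2}, which is unconditional. For the group $\mathrm{PGL}_2$ over $\R$ it says the following. For one of the indices $i$ and every $m\geqslant1$, there are $m$ lengths of closed geodesics on $X_i$ that are linearly independent over $\Q$ modulo the span of all lengths on $X_{3-i}$. The line through each of these lengths meets $\Delta(X_1,X_2)$, so (a) holds. \hfill$\Box$

\vskip3mm
For Theorem 3 we need a local fact, whose proof is postponed to the Appendix.

\begin{lemma}\label{L:vol}
The volume of a compact open subgroup of $D_S^1$ is determined by the image of its Haar probability measure under $\Trd\colon D^1_S\to k_S$.
\end{lemma}

\noindent\emph{Proof of Theorem 3.} Let $X_1$ be a congruence surface, and let $X_2$ be isospectral to it. By \cite{Re}, $X_2$ is arithmetic and commensurable with $X_1$. So the notations of \S\ref{S:dens} apply. We write $\cK^{(i)}$ for the closure of $\Gamma_i[1]$.

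Let $h$ be an even locally constant function on $k_S$. For $\gamma\in\Gamma$, set $F(\gamma)=h(\Trd x)$ if $\gamma=[x]$ with $x\in\Gamma[1]$, and $F(\gamma)=0$ otherwise. The first case occurs exactly when $4\cosh^2(\ell/2)$ is a square in $k$, where $\ell$ is the translation length of $\gamma$. Thus $F(\gamma)$ is a function of $\ell$, and it is the same function for both groups.

Also, $F$ is a class function that factors through a finite quotient of $\Gamma$. By the Chebotarev theorem for closed geodesics \cite{PP}, the average of $F$ over the oriented primitive closed geodesics of length at most $r$ tends, as $r\to\infty$, to its average over that quotient. Since $\Gamma[1]$ is dense in $\cK_S$, the limit is
$$\frac1{d(\Gamma)\vol(\cK_S)}\int_{\cK_S}h(\Trd g)\,dg .$$
As $m_{X_1}=m_{X_2}$, this number is the same for $\Gamma_1$ and $\Gamma_2$.

Taking $h=1$ gives $d(\Gamma_1)=d(\Gamma_2)$. Both groups $\cK^{(i)}_S$ contain $-1$, so the images of their Haar probability measures under the trace are even, and therefore coincide. By Lemma \ref{L:vol}, $\vol\cK_S^{(1)}=\vol\cK_S^{(2)}$.

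By strong approximation, the groups $D^1\cap\cK^{(1)}$ and $D^1\cap\cK^{(2)}$ then have the same coarea in $\bH$. The first of them is $\Gamma_1[1]$. Hence
$$\mathrm{area}(X_2)=[D^1\cap\cK^{(2)}:\Gamma_2[1]]\cdot\mathrm{area}(X_1).$$
Isospectral surfaces have equal area, so the index is $1$, and $X_2$ is a congruence surface. \hfill$\Box$

\vskip3mm
Corollary 1 follows: by Theorem 3 both surfaces are congruence surfaces, and since $\Delta(X_1,X_2)$ is empty, we are in case (b) of Theorem 2. In particular, the arithmetic surfaces of Theorem 1(ii) are not congruence surfaces.

\vskip6mm
\centerline{\sc Appendix. Proof of Lemma \ref{L:vol}}
\vskip3mm

The argument is the $p$-adic method of stationary phase. Fix $v\in S$ and a nontrivial additive character $\psi_v$ of $k_v$. Let $h_v$ be the characteristic function of a compact open neighborhood of $2$ that does not contain $-2$. For a locally constant compactly supported function $f$ on $D_v^1$ and $y\in k_v$, set
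$$I_v(f,y)=\int_{D^1_v} f(g)\,h_v(\Trd g)\,\psi_v(y\Trd g)\,dg .$$

The only critical points of $\Trd$ on $D^1_v$ are $\pm1$. If $f(1)=0$, the measure $f(g)h_v(\Trd g)\,dg$ is supported away from them. Its image under $\Trd$ then has a locally constant compactly supported density, so $I_v(f,y)=0$ for large $|y|$. Fix a function $f_v$ with $f_v(1)=1$. It follows that for every $f$,
\begin{equation}\tag{A.1}\label{E:A1}
I_v(f,y)=f(1)\,I_v(f_v,y)\qquad\text{for all sufficiently large }|y|.
\end{equation}

We claim that $I_v(f_v,y)\ne0$ for large $|y|$. For a pure quaternion $x$, put $Q(x)=x^2\in k_v$. This is a nondegenerate ternary quadratic form; let $b$ be its polar form. The map
$$x\mapsto g=\bigl(x+\sqrt{1+Q(x)}\bigr)^2$$
is an analytic chart at $1\in D_v^1$, in which $\Trd g=2+4Q(x)$. By (\ref{E:A1}), we may take $f_v$ to be the characteristic function of the image of a small lattice $\Lambda$. Then $I_v(f_v,y)$ is a nonzero multiple of $G(y)=\int_\Lambda\psi_v(4yQ(x))\,dx$. We have
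$$|G(y)|^2=\vol(\Lambda)\int_{\Lambda_y}\psi_v(4yQ(u))\,du,$$
where $\Lambda_y$ is the open subgroup of those $u\in\Lambda$ for which $\psi_v(4y\,b(\cdot,u))$ is trivial on $\Lambda$. The elements of $\Lambda_y$ have size $O(|y|^{-1})$. So for large $|y|$ the integrand is identically $1$, which proves the claim.

Now let $\cK_S$ be a compact open subgroup of $D^1_S$. Its characteristic function is a finite sum of products of functions on the factors $D_v^1$, and takes the value $1$ at the identity. So if all $|y_v|$ are large, (\ref{E:A1}) yields
$$\frac1{\vol(\cK_S)}\int_{\cK_S}\prod_{v\in S}h_v(\Trd g_v)\,\psi_v(y_v\Trd g_v)\,dg=\frac1{\vol(\cK_S)}\prod_{v\in S}I_v(f_v,y_v).$$
The left side depends only on the image of the Haar probability measure under the trace. The product on the right is nonzero and independent of $\cK_S$. This proves the lemma. \hfill$\Box$

\begin{thebibliography}{99}
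\bibitem{BW} P.~B\'erard, D.~Webb, \emph{On ne peut pas entendre l'orientabilit\'e d'une surface}, C. R. Acad. Sci. Paris {\bf 320} (1995), 533--536.
\bibitem{Bu} P.~Buser, \emph{Geometry and Spectra of Compact Riemann Surfaces}, Birkh\"auser, 1992.
\bibitem{Ca} H.~Carayol, \emph{Sur la mauvaise r\'eduction des courbes de Shimura}, Compositio Math. {\bf 59} (1986), 151--230.
\bibitem{Ch} C.~Chevalley, \emph{Deux th\'eor\`emes d'arithm\'etique}, J. Math. Soc. Japan {\bf 3} (1951), 36--44.
\bibitem{DDMM} T.~Dokchitser, V.~Dokchitser, C.~Maistret, A.~Morgan, \emph{Arithmetic of hyperelliptic curves over local fields}, Math. Ann. {\bf 385} (2023), 1213--1322.
\bibitem{Fa} G.~Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. {\bf 73} (1983), 349--366.
\bibitem{GMW} C.~Gordon, E.~Makover, D.~Webb, \emph{Transplantation and Jacobians of Sunada isospectral Riemann surfaces}, Adv. Math. {\bf 197} (2005), 86--119.
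\bibitem{KM} J.~Katz, D.~B.~McReynolds, \emph{Isospectral congruence manifolds, spectral rigidity, and a converse to Vign\'eras}, arXiv:2610.39874.
\bibitem{LL} J.-P.~Labesse, R.~P.~Langlands, \emph{$L$-indistinguishability for $\mathrm{SL}(2)$}, Canad. J. Math. {\bf 31} (1979), 726--785.
\bibitem{MR} C.~Maclachlan, A.~W.~Reid, \emph{The Arithmetic of Hyperbolic 3-Manifolds}, Springer, 2003.
\bibitem{PP} W.~Parry, M.~Pollicott, \emph{The Chebotarov theorem for Galois coverings of Axiom A flows}, Ergodic Theory Dynam. Systems {\bf 6} (1986), 133--148.
\bibitem{PRa} D.~Prasad, C.~S.~Rajan, \emph{On an Archimedean analogue of Tate's conjecture}, J. Number Theory {\bf 99} (2003), 180--184.
\bibitem{PR1} G.~Prasad, A.~S.~Rapinchuk, \emph{Weakly commensurable arithmetic groups and isospectral locally symmetric spaces}, Publ. Math. IH\'ES {\bf 109} (2009), 113--184.
\bibitem{PR2} G.~Prasad, A.~S.~Rapinchuk, \emph{On the fields generated by the lengths of closed geodesics in locally symmetric spaces}, arXiv:1110.0141.
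\bibitem{Ra} C.~S.~Rajan, \emph{Some questions on spectrum and arithmetic of locally symmetric spaces}, arXiv:1010.5411.
\bibitem{Re} A.~W.~Reid, \emph{Isospectrality and commensurability of arithmetic hyperbolic 2- and 3-manifolds}, Duke Math. J. {\bf 65} (1992), 215--228.
\bibitem{Sh} G.~Shimura, \emph{Construction of class fields and zeta functions of algebraic curves}, Ann. of Math. {\bf 85} (1967), 58--159.
\bibitem{Su} T.~Sunada, \emph{Riemannian coverings and isospectral manifolds}, Ann. of Math. {\bf 121} (1985), 169--186.
\bibitem{Ta} K.~Takeuchi, \emph{Arithmetic triangle groups}, J. Math. Soc. Japan {\bf 29} (1977), 91--106.
\bibitem{Vi} M.-F.~Vign\'eras, \emph{Vari\'et\'es riemanniennes isospectrales et non isom\'etriques}, Ann. of Math. {\bf 112} (1980), 21--32.
\end{thebibliography}

\end{document}
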